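\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title[Beyond Littlewood's bounds]{Beyond Littlewood's bounds for the log-derivative of $L$-functions over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a fixed finite field $\F_q$ we show that, for all but $q^{o(k)}$ Dirichlet characters modulo $T^k$, Littlewood's estimate for the log-derivative in the critical strip improves in order of magnitude, and the bound he conjectured on the $1$-line holds.
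\end{abstract}

\maketitle

\section{Introduction}

The Riemann hypothesis (RH) implies Littlewood's estimates (see \cite[Chapter XIV]{Tit})
\begin{equation}\label{eq:little}
\frac{\zeta'}{\zeta}(\sigma+it)\ll(\log t)^{2-2\sigma}\quad(\tfrac12<\sigma<1),\qquad |\zeta(1+it)|\le(2e^{\gamma}+o(1))\log\log t .
\end{equation}
Chirre and Gon\c{c}alves \cite{CG} made the first one explicit, and \cite{CC,CM} contain results of the same kind. Both bounds are believed to be too large: the exponent $2-2\sigma$ should be $1-\sigma$, and the constant $2e^\gamma$ should be $e^\gamma$ (see \cite{Mon,GS}). In each case the loss arises because RH gives no cancellation among the primes below $(\log t)^2$. Our aim is to obtain such cancellation in the function field model of the problem, outside a set of subpolynomial size.

Fix a power $q$ of a prime $p$; all implied constants may depend on $q$. Let $\X_k$ be the group of Dirichlet characters of $\F_q[T]$ modulo $T^k$. These characters correspond to the twists $n^{it}$ with $|t|\le q^k$, so that $k\log q$ plays the part of $\log t$. Put $|A|=q^{\deg A}$ and
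$$
L(s,\chi)=\sum_{A\text{ monic}}\frac{\chi(A)}{|A|^s},\qquad \psi_m(\chi)=\sum_{\substack{A\text{ monic}\\ \deg A=m}}\Lambda(A)\chi(A),
$$
where $\Lambda(A)=\deg P$ if $A$ is a power of the prime $P$, and $\Lambda(A)=0$ otherwise. Here RH is a theorem of Weil (see \cite{Ros}). For non-principal $\chi$ one has
\begin{equation}\label{eq:weil}
|\psi_m(\chi)|\le\min\big(q^m-1,\;kq^{m/2}\big),
\end{equation}
and this yields the analogues of \eqref{eq:little}:
\begin{gather*}
\frac{L'}{L}(\sigma+it,\chi)\ll_\sigma k^{2-2\sigma},\qquad \Big|\frac{L'}{L}(1+it,\chi)\Big|\le(2+o(1))\log k,\\
|L(1+it,\chi)|\le(2+o(1))\,e^\gamma\big(1-\tfrac1q\big)\log_qk .
\end{gather*}

\begin{theorem}\label{thm:main}
There are sets $\mathcal E_k\subset\X_k$ with $|\mathcal E_k|=q^{o(k)}$ such that the following bounds hold as $k\to\infty$, uniformly for $\chi\in\X_k\setminus\mathcal E_k$ and $t\in\R$. For fixed $\frac12<\sigma<1$,
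\begin{equation}\label{eq:strip}
\Big|\frac{L'}{L}(\sigma+it,\chi)\Big|+|\log L(\sigma+it,\chi)|\ll_\sigma k^{2-2\sigma}\exp\big(-(2\sigma-1)(\log k)^{1/3}\big).
\end{equation}
On the $1$-line,
\begin{equation}\label{eq:line}
\begin{split}
\Big|\frac{L'}{L}(1+it,\chi)\Big|&\le(1+o(1))\log k,\\
|L(1+it,\chi)|&\le(1+o(1))\,e^\gamma\big(1-\tfrac1q\big)\log_qk .
\end{split}
\end{equation}
\end{theorem}

Some exceptions to \eqref{eq:strip} must be allowed, since the order $k^{2-2\sigma}$ is attained (see \S\ref{sec:example}). The constants in \eqref{eq:line} are sharp. In fact we find the maximal order on the $1$-line in almost every coset of $\X_{\lfloor\theta k\rfloor}$. Such a coset is the analogue of an interval of length $t^\theta$ at height $t$.

\begin{corollary}\label{cor}
Fix $0<\theta<1$. All but $q^{o(k)}$ of the cosets $\mathcal I$ of $\X_{\lfloor\theta k\rfloor}$ in $\X_k$ satisfy
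$$
\max_{\chi\in\mathcal I}\Big|\frac{L'}{L}(1,\chi)\Big|\sim\log k\qquad\text{and}\qquad\max_{\chi\in\mathcal I}|L(1,\chi)|\sim e^\gamma\big(1-\tfrac1q\big)\log_qk .
$$
\end{corollary}

Both results come from an estimate for sums over primes. Note that \eqref{eq:weil} gives no cancellation when $q^m\le k^2$.

\begin{theorem}\label{thm:primes}
Fix $\eps>0$. For all but $q^{o(k)}$ characters $\chi\in\X_k$ we have
$$
|\psi_m(\chi)|\le q^m\exp\big(-(\log k)^{1/3}\big)\qquad\text{for every $m$ with } q^m\ge k^{1+\eps}.
$$
\end{theorem}

The usual way to count exceptions is Linnik's: take a high moment and apply orthogonality or the large sieve (see \cite{GS}, and \cite{Lum} for function fields). For $q^m=k^A$ with $1<A\le2$ this leaves $q^{k/A+o(k)}$ characters. That is never below the square root of the size of the family, and it approaches the whole family as $A\to1$. Geometric methods reach further moments when the characteristic is large \cite{Saw}, but for an arbitrary fixed $q$ we know of no earlier improvement of the exponent $1/A$. Theorem \ref{thm:primes} replaces it by $0$. We deduce this from an inverse theorem, according to which polynomially many large Fourier coefficients can only be caused by a subgroup.

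\begin{theorem}\label{thm:inverse}
Fix an integer $N\ge2$ and $0<\eta<1$, and let $n$ be sufficiently large. Let $G$ be a finite abelian group of exponent dividing $N$, with $\log|G|\ge(\log n)^6$. Let $\mu$ be a probability measure on $G$ supported on at most $n$ points, and let $a:G\to\mathbb C$ satisfy $|a|\le\mu$. Suppose that
$$
\Big|\sum_{g\in G}a(g)\chi(g)\Big|\ge\exp\big(-(\log n)^{1/3}\big)
$$
for at least $|G|^\eta$ characters $\chi$ of $G$. Then some subgroup of index at least $|G|^{\eta/8}$ has a coset of $\mu$-measure at least $\exp(-(\log n)^{0.95})$.
\end{theorem}

The proof studies the entropy of the random walk generated by $\mu$. The hypothesis prevents the walk from mixing. The polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2} then gives a large quotient in which the walk has small entropy; a similar use of large spectra appears in \cite{BLR}. This is information about sums of many steps, and the main difficulty is to descend to a single step. We do so by combining Cohen's theorem on moderate doubling \cite{Coh}, which we extend from $\F_2$ to bounded exponent, with a variational argument in which $\mu$ is replaced by nearby measures. For the primes, the resulting subgroup is ruled out by an auxiliary polynomial in the spirit of Stepanov's method. That method normally works in the range of Weil's bound (see \cite{Kop} for a recent account). We can go further because we have many equations at once.

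We prove nothing about $\zeta(s)$ itself: the argument needs a family of essentially bounded exponent, and the Frobenius map. We also do not know whether the exceptions to \eqref{eq:line} can be removed.

\section{Lemmata}

Throughout, $G$ is a finite abelian group of exponent dividing $N$, and random variables take finitely many values. We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy, with natural logarithms. If $V$ is a subgroup, $X/V$ denotes the image of $X$ in $G/V$. For independent $X,Y,Z$ we use the bound $H(X+Y)\ge H(X)$ and the Kaimanovich--Vershik inequality (see \cite[Appendix A]{GGMT1})
\begin{equation}\label{eq:KV}
H(X+Y+Z)-H(X+Y)\le H(Y+Z)-H(Y).
\end{equation}
The Ruzsa distance is $d[X;Y]=H(X'-Y')-\frac12H(X)-\frac12H(Y)$, where $X',Y'$ are independent copies of $X,Y$. We quote two results.

\begin{proposition}[Polynomial Freiman--Ruzsa]\label{prop:pfr}
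There is a constant $c_N$ such that for all $G$-valued $X,Y$ there is a subgroup $V$ with
$$
H(X/V)\le c_N\,d[X;Y]\qquad\text{and}\qquad\log|V|\le H(X)+c_N\,d[X;Y].
$$
\end{proposition}

Indeed, \cite[Theorem 1.3]{GGMT2} gives $V$ with $d[X;U_V]\ll N^3d[X;Y]$, where $U_V$ is uniform on $V$. Both bounds follow, because $d[X;U_V]=H(X/V)+\frac12\log|V|-\frac12H(X)$ and $H(X)\le H(X/V)+\log|V|$.

\begin{proposition}[Balog--Szemer\'edi--Gowers, {\cite[Lemma A.2]{GGMT1}}]\label{prop:bsg}
Let $Z_1,Z_2$ be $G$-valued, not necessarily independent, and let $Z_3=Z_1+Z_2$. Then
$$
\sum_z\Pr(Z_3=z)\,d[(Z_1|Z_3=z);(Z_2|Z_3=z)]\le3I(Z_1;Z_2)+2H(Z_3)-H(Z_1)-H(Z_2).
$$
\end{proposition}

Any two of the $Z_i$ determine the third, so the right-hand side equals $\sum_{i<j}I(Z_i;Z_j)$.

The next lemma is proved by Marton's sequential coupling \cite{Mar}.

\begin{lemma}[Decoupling]\label{lem:dec}
Let $n\ge3$ and $1/n\le\iota\le1$. Let $X_1,\dots,X_u$ take values in a subset of $G$ with at most $n$ elements. Suppose that, given $W$, they are exchangeable with common law $\nu_W$, and that $I(X_u;X_1,\dots,X_{u-1}\,|\,W)\le\iota$. Then
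$$
\E\,H(\nu_W^{*u})\le H(X_1+\dots+X_u\,|\,W)+4u\sqrt\iota\,\log n .
$$
\end{lemma}

\begin{proof}
Given $W$, generate pairs $(X_i,\tilde X_i)$ one after another. At step $i$ use a maximal coupling of the law of $X_i$ given $W,X_1,\dots,X_{i-1}$ with $\nu_W$. Given $W$, the $\tilde X_i$ are then independent with law $\nu_W$. Exchangeability gives $I(X_i;X_1,\dots,X_{i-1}|W)\le\iota$, so $\Pr(\tilde X_i\ne X_i)\le\sqrt\iota$ by the inequalities of Pinsker and Jensen. Hence
$$
H(\tilde X_i-X_i)\le\sqrt\iota\,\big(\log(e/\sqrt\iota)+2\log n\big)\le4\sqrt\iota\,\log n .
$$
Finally, $H(\sum\tilde X_i|W)\le H(\sum X_i|W)+\sum H(\tilde X_i-X_i)$.
\end{proof}

We also need an entropy form of the fact that the almost periods of a small set generate a small subgroup (compare \cite{SY}).

\begin{lemma}[Small increments]\label{lem:inc}
Let $S,X$ be independent with $H(S+X)-H(S)\le\frac1{32}$. Then there is a subgroup $V$ with $\log|V|\le4H(S)\log N$ such that $X/V$ takes some value with probability at least $\frac12$.
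\end{lemma}

\begin{proof}
Choose $V$ to minimize $H(S/V)+\log|V|/(4\log N)$. Comparison with the trivial subgroup bounds $|V|$. The quantity $H(S+X)-H(S)=I(X;S+X)$ does not increase on reduction modulo $V$, so from now on we work in $G/V$.

For $g\ne0$, minimality gives $H(S\,|\,S/\langle g\rangle)\le\frac14$. A probability vector $(r_i)$ on a cycle of length at least two satisfies
$$
\sum_i\min(r_i,r_{i+1})\le2\big(1-\max_ir_i\big)\le2H(r).
$$
Applying this on each coset of $\langle g\rangle$, we see that the laws of $S$ and $S+g$ are at total variation distance at least $\frac12$. On the other hand, let $x,x'$ be independent samples of $X$. By Pinsker's inequality the mean distance between the laws of $S+x$ and $S+X$ is at most $\frac18$, so the mean distance between those of $S+x$ and $S+x'$ is at most $\frac14$. Therefore $x=x'$ with probability at least $\frac12$, and the lemma follows.
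\end{proof}

\subsection{Moderate doubling}

For $N=2$ the following result is due to Cohen \cite{Coh}. We keep his strategy, including his passage from fibrewise subgroups to a global one (Lemma \ref{lem:fib}), and run it on the $N\times N$ arrays of \cite{GGMT2}.

\begin{proposition}\label{prop:cohen}
For every $\eps>0$ there is $K_0=K_0(N,\eps)$ with the following property. If $X$ is $G$-valued and $X'$ is an independent copy, then there is a subgroup $V$ with
$$
\log|V|\le K_0H(X)\qquad\text{and}\qquad H\big((X+X')/V\big)\ge(2-\eps)H(X/V).
$$
\end{proposition}

By a \emph{tuple} we mean a family $\bX=(X_a)_{a\in\Z/N\Z}$ of independent variables in some group $G$ as above. Put
$$
h(\bX)=\sum_aH(X_a),\qquad\Delta(\bX)=h(\bX)-H\Big(\sum_aX_a\Big).
$$
Call $\bX$ \emph{$K$-diffuse} if $h(\bX/V)\ge(1-1/K)h(\bX)$ whenever $\log|V|\le Kh(\bX)$. If $V$ violates this condition, then $\log|V|$ is at most $K^2$ times the entropy lost on passing to $G/V$. Taking such quotients repeatedly, we find that
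\begin{equation}\label{eq:reduce}
\text{$\bX/V$ is $K$-diffuse for some $V$ with $\log|V|\le K^2h(\bX)$.}
\end{equation}
In the same way two tuples $\bX,\mathbf Y$ can be made $K$-diffuse at once, with $\log|V|\le K^2(h(\bX)+h(\mathbf Y))$.

Let $\rho(K)$ be the supremum of $\Delta/h$ over all $K$-diffuse tuples with $h>0$, and let $\rho$ be the limit of this non-increasing function as $K\to\infty$. It suffices to show that $\rho=0$, for then Proposition \ref{prop:cohen} follows from \eqref{eq:reduce} applied to $(X,X',0,\dots,0)$.

Assume that $\rho>0$. Call a sequence of tuples \emph{extremal} if its terms are $K$-diffuse with $K\to\infty$ and satisfy $\Delta/h\to\rho$. In the rest of this subsection, asymptotic notation refers to such a sequence, and $h=h(\bX)$.

\begin{lemma}[Fibres]\label{lem:fib}
Let $\bX$ run through an extremal sequence. Let $U_a$ be labels such that the $N$ pairs $(X_a,U_a)$ are independent, and let $\bX_\bu$ be the tuple conditioned on $(U_a)=\bu$. If $V(\bu)$ are subgroups with $\E\log|V(\bu)|=O(h)$, then
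$$
\E\,\Delta(\bX_\bu)\le\rho\,\E\,h\big(\bX_\bu/V(\bu)\big)+o(h).
$$
\end{lemma}

\begin{proof}
Fix $K'$. By \eqref{eq:reduce} there are $V'(\bu)\supset V(\bu)$ with $\E\log|V'(\bu)|=O_{K'}(h)$ and $\Delta(\bX_\bu/V'(\bu))\le\rho(K')\,h(\bX_\bu/V(\bu))$. As $K'$ is arbitrary, it is enough to prove that
\begin{equation}\label{eq:fib}
\E\,\Delta(\bX_\bu)\le\E\,\Delta\big(\bX_\bu/V'(\bu)\big)+o(h).
\end{equation}

Every tuple satisfies $\Delta=\sum_{j=1}^{N-1}H(X_j|X_0+\dots+X_j)$. Fix $j$ and write $\bu=(u,w)$, where $w$ is the $j$-th label. Let $X$ be the sum of the entries of $\bX_\bu$ with index below $j$, and let $Y$ be its $j$-th entry. The law of $X$ depends only on $u$, and that of $Y$ only on $w$. Write $V'=V'(u,w)$. For any subgroup $B$, revealing $Y/V'$, then $Y/B$, then $Y$ gives
\begin{align*}
H(Y|X+Y)\le{}&H\big(Y/V'\,\big|\,(X+Y)/V'\big)\\
&+\big[H(X/B)-H(X/(B+V'))\big]+H(Y\,|\,Y/B).
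\end{align*}
Here we used that $X+Y$ and $Y/V'$ determine $X/(B+V')$.

Take $B=V'(u,w_1)+\dots+V'(u,w_i)$, where the $w_l$ are new independent copies of $U_j$ and $i$ is uniform in $\{0,\dots,J-1\}$, with $J$ fixed. The expectation of the bracket telescopes and is at most $h/J$. The subgroup $B$ is independent of $(X_j,U_j)$, so the last term has expectation at most the mean over $B$ of $H(X_j\,|\,X_j/B)$. Since $\E\log|B|=O_{J,K'}(h)$, we have $\log|B|\le Kh$ with probability $1-o(1)$. By diffuseness, the mean is then $o(h)$. Summing over $j$ and letting $J\to\infty$ proves \eqref{eq:fib}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cohen}]
Let $\bX$ run through an extremal sequence. Take independent $X_{a,b}$, for $a,b\in\Z/N\Z$, with $X_{a,b}$ a copy of $X_a$. Form the tuples $\mathbf R,\mathbf C,\mathbf D$ of row, column and diagonal sums,
$$
R_b=\sum_aX_{a,b},\qquad C_a=\sum_bX_{a,b},\qquad D_c=\sum_{a+b=c}X_{a,b},
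$$
and let $\Sigma$ be the total sum. Pass to a quotient in which $\mathbf C$ and $\mathbf D$ are $K^{1/3}$-diffuse. This needs a subgroup with $\log|V|\le2NK^{2/3}h$. Hence $h(\bX)$ drops by at most $h/K$, the tuple $\bX$ remains $K/2$-diffuse, and the sequence remains extremal.

Let $(\bP,\bQ)$ be one of $(\mathbf R,\mathbf D)$, $(\mathbf R,\mathbf C)$, $(\mathbf D,\mathbf C)$. The entries on a $\bP$-line form a copy of $\bX$ and lie on distinct $\bQ$-lines. Let $\bX^j$ be the tuple of entries on the $j$-th $\bP$-line, conditioned on $\bQ$ and on the entries of the $\bP$-lines $0,\dots,j-1$. This conditioning is of the kind in Lemma \ref{lem:fib}: the label of an entry consists of the sum of its $\bQ$-line and the earlier entries on that line. The chain rule gives
$$
\sum_j\E\,h(\bX^j)=Nh-h(\bQ),\qquad H(\bP|\bQ)\ge\sum_j\E\big[h(\bX^j)-\Delta(\bX^j)\big].
$$
Also $H(\bP)=N(h-\Delta(\bX))$ and $H(\Sigma)=h(\bQ)-\Delta(\bQ)$. Therefore
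$$
I(\bP;\bQ|\Sigma)=H(\bP)-H(\Sigma)-H(\bP|\bQ)\le\Delta(\bQ)+\sum_j\E\,\Delta(\bX^j)-N\Delta(\bX).
$$
Let $V^j$ be any subgroups depending on the labels of $\bX^j$, with $\E\log|V^j|=O(h)$. Since $\Delta(\bX)=\rho h+o(h)$, Lemma \ref{lem:fib} yields
\begin{equation}\label{eq:three}
I(\bP;\bQ|\Sigma)+\big[\rho h(\bQ)-\Delta(\bQ)\big]+\rho\sum_j\E\big[h(\bX^j)-h(\bX^j/V^j)\big]\le o(h).
\end{equation}
The middle term is at least $-o(h)$ because $\bQ$ is diffuse, and the other terms are non-negative. So each term is $o(h)$. In particular, as $h\le h(\mathbf D)\le Nh$, the tuples $\mathbf D$ form an extremal sequence.

Put $Z_1=\sum aC_a$, $Z_2=\sum bR_b$ and $Z_3=\sum cD_c$. The exponent of $G$ divides $N$, so $Z_1+Z_2=Z_3$. By \eqref{eq:three}, $I(Z_i;Z_j|\Sigma)=o(h)$ for $i\ne j$. Apply Proposition \ref{prop:bsg} conditionally on $\Sigma$, and then Proposition \ref{prop:pfr}. We obtain a subgroup $V$, depending on $(\Sigma,Z_3)$ and hence only on $\mathbf D$, with
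$$
\E\log|V|=O(h)\qquad\text{and}\qquad H(Z_2/V\,|\,\Sigma,Z_3)=o(h).
$$

Now take $(\bP,\bQ)=(\mathbf R,\mathbf D)$ and $j=N-2$. Given the labels, $Z_2$ differs by a constant from $-R_{N-2}$, and $R_{N-2}$ is the sum of the independent entries of $\bX^{N-2}$. Thus $\E\,h(\bX^{N-2}/V)=o(h)$. Then \eqref{eq:three} with $V^{N-2}=V$ gives $\E\,h(\bX^{N-2})=o(h)$. The only other unrevealed entry on the diagonal of $X_{1,N-2}$ is $X_{0,N-1}$, so
\begin{equation}\label{eq:pair}
H(X_1\,|\,X_0+X_1)=o(h).
\end{equation}
The quotient taken at the start lowered the left side by at most $h/K$. Hence \eqref{eq:pair} holds for every extremal sequence. We apply it to $\mathbf D$, whose entries are independent copies of $R=\sum_aX_a$, and get
\begin{equation}\label{eq:RR}
2H(R)-H(R+R')=o(h).
\end{equation}

However, by \eqref{eq:KV},
$$
H(R+R')-H(R)\le\sum_a\big[H(R)-H(R-X_a)\big]=h-\sum_aH(X_a|R).
$$
For each $a_0$ we have $\Delta(\bX)=H(\bX|R)\le\sum_{a\ne a_0}H(X_a|R)$. Averaging over $a_0$ gives $\sum_aH(X_a|R)\ge\frac N{N-1}\Delta(\bX)$. As $H(R)=h-\Delta(\bX)$, it follows that
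$$
2H(R)-H(R+R')\ge\frac{\Delta(\bX)}{N-1}.
$$
This contradicts \eqref{eq:RR}, so $\rho=0$.
\end{proof}

\subsection{Common zeros of traces}

\begin{lemma}[Auxiliary polynomial]\label{lem:step}
Let $Q=p^d$, and let $\kappa,r$ be positive integers with $2r\le\kappa$ and $5r\le d-\kappa$. Let $E$ be a set of positive integers below $p^\kappa$ with $|E|>2dp^{\kappa-r}$. For each $e\in E$ let $f_e\in\F_Q[x]$ have degree $e$ and contain only monomials with exponent prime to $p$. Then
$$
\#\big\{x\in\F_Q^*:\ \Tr_{\F_Q/\F_p}f_e(x)=0\text{ for all }e\in E\big\}<2Qp^{-r}.
$$
\end{lemma}

\begin{proof}
Put $b=2r$ and $g=d-\kappa$. Let $\mathcal B$ be the set of integers $0\le u<p^{d-r}$ whose base-$p$ digits vanish in the positions $[b,b+\kappa)$. Thus $|\mathcal B|=p^{g-r}$. We look for $\lambda_{u,e}\in\F_Q$, not all zero, such that
\begin{equation}\label{eq:system}
\sum_{u\in\mathcal B}\sum_{e\in E}\lambda_{u,e}\,x^u\sum_{2b\le i<d}f_e(x)^{p^i}\equiv0\pmod{x^{Q-1}-1}.
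\end{equation}

For a given $i$, the exponents that occur have the form $u+p^il$ with $0\le l<p^\kappa$. Multiplication by $p^{d-i}$ modulo $Q-1$ rotates digits. It sends $u+p^il$ to $u'+l$, and moves the positions $[i-g,i)$ of $u$ to the positions $[\kappa,d)$ of $u'$. The intervals $[i-g,i)$ and $[b,b+\kappa)$ share
$$
\min(i-b,\ \kappa,\ g,\ d+b-i)\ge b
$$
positions. So $\lfloor u'/p^\kappa\rfloor$ takes at most $p^{g-b}$ values, and $u'+l$ takes at most $2p^{d-b}$ values. Hence \eqref{eq:system} consists of at most $2dp^{d-2r}$ linear equations. There are $p^{g-r}|E|>2dp^{d-2r}$ unknowns, so a non-zero solution exists.

By \eqref{eq:system}, the polynomial
$$
\Phi(x)=\sum_{u,e}\lambda_{u,e}\,x^u\sum_{0\le i<2b}f_e(x)^{p^i}
$$
vanishes at every point that we are counting. Its degree is less than $p^{d-r}+p^{4r+\kappa}\le2Qp^{-r}$. It remains to show that $\Phi\ne0$.

The integers $u+p^be$, for $u\in\mathcal B$ and $e\in E$, are distinct. Let $z=u_0+p^be_0$ be the largest with $\lambda_{u_0,e_0}\ne0$. Suppose that $u+p^il=z$, where $\lambda_{u,e}\ne0$ and $x^l$ occurs in $f_e$. The digit of $z$ in position $b$ is non-zero because $p\nmid e_0$, and this excludes $i>b$. For $i\le b$ we have $u+p^il\le u+p^be\le z$, so $i=b$, $l=e=e_0$ and $u=u_0$. Thus $x^z$ has a non-zero coefficient in $\Phi$.
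\end{proof}

\section{Proof of Theorem \ref{thm:inverse}}

Write $\ell=\log|G|$ and $\LL=\log n$. Implied constants may depend on $N$ and $\eta$, and $o(\cdot)$ refers to $n\to\infty$. All measures are supported on the support of $\mu$, or on its image in a quotient.

\subsection{A walk of deficient entropy}

Let $m=\lfloor\eta\ell/(4\LL^{1/3})\rfloor$. By Parseval's identity,
$$
\max_s\mu^{*m}(s)\ge\sum_s|a^{*m}(s)|^2\ge|G|^{\eta-1}e^{-2m\LL^{1/3}}\ge e^{-(1-\eta/2)\ell}.
$$
Let $(X_1,\dots,X_m)$ have the law $\mu^{\otimes m}$ conditioned on the sum being a maximizing $s$. This law is exchangeable, and its relative entropy with respect to $\mu^{\otimes m}$ is at most $(1-\eta/2)\ell$. The sum of any block of the $X_i$ is a function both of that block and of its complement. Its entropy is therefore at most their mutual information, which is at most $(1-\eta/2)\ell$.

Let $d_j$ be the expected relative entropy, with respect to $\mu$, of the law of $X_j$ given $X_1,\dots,X_{j-1}$. The $d_j$ are non-negative and non-decreasing, and their sum is at most $\ell$. So $d_j\ll\LL^{1/3}$ for $j\le m/2$. Let $u$ be the largest power of two not exceeding $\ell\LL^{-0.9}$. By the pigeonhole principle there is $j\le m/2-u$ with
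$$
d_{j+u}-d_{j+1}\ll\frac um\,\LL^{1/3}\ll\LL^{-7/30}.
$$
With $W=(X_1,\dots,X_j)$, the left side equals $I(X_{j+u};X_{j+1},\dots,X_{j+u-1}|W)$. Lemma \ref{lem:dec} gives
$$
\E\,H(\nu_W^{*u})\le(1-\eta/2)\ell+O\big(\ell\LL^{-1/60}\big).
$$
Moreover $u\,\E\,\KL(\nu_W\|\mu)=ud_{j+1}=o(\ell)$. Hence some $\nu=\nu_w$ satisfies
\begin{equation}\label{eq:nu}
H(\nu^{*u})+u\,\KL(\nu\|\mu)\le(1-\eta/4)\ell .
\end{equation}
In particular $\KL(\nu\|\mu)\ll\LL^{0.9}$.

\subsection{Shortening the walk}

Let $K_0$ be the constant in Proposition \ref{prop:cohen} for $2-\eps=2^{0.99}$. Fix an integer $J$ with $(3K_0+1)c_N/J\le\eta/10$. There is $m_0\in\{u/2,u/4,\dots,u/2^J\}$ with
$$
H(\nu^{*2m_0})-H(\nu^{*m_0})\le\ell/J.
$$
The left side is $d[X;-X]$ for $X$ of law $\nu^{*m_0}$. By Proposition \ref{prop:pfr} and \eqref{eq:nu}, there is a subgroup $V_0$ with $\log|V_0|\le(1-\eta/4+c_N/J)\ell$, modulo which $\nu^{*m_0}$ has entropy at most $c_N\ell/J$.

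Let $M$ be the power of two in $[\LL^4,2\LL^4)$, and put $v=m_0/M$. Then $v\asymp\ell\LL^{-4.9}$, and $v$ is an integer because $\ell\ge\LL^6$. For $i=1,\dots,\log_2M$, apply Proposition \ref{prop:cohen} to the walk of length $m_0/2^i$ in the current quotient, and divide by the subgroup it provides. By induction, after step $i$ that walk has entropy at most $2^{-0.99i}c_N\ell/J$. The logarithms of the orders of these subgroups add up to at most $3K_0c_N\ell/J$. We arrive at a quotient $G_1$ of $G$ with
\begin{equation}\label{eq:G1}
\log|G_1|\ge\Big(\frac\eta4-\frac\eta{10}\Big)\ell .
\end{equation}
From now on $\mu$ and $\nu$ denote their images in $G_1$. They satisfy
\begin{equation}\label{eq:short}
H(\nu^{*v})\le M^{-0.99}\ell\ll v\LL^{0.94},\qquad\KL(\nu\|\mu)\ll\LL^{0.9}.
\end{equation}

\subsection{The variational step}

Let $\lambda$ minimize
$$
\Psi(\lambda)=H(\lambda^{*v})+\tfrac12v\,\KL(\lambda\|\mu)
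$$
among probability measures on the support of $\mu$. By \eqref{eq:short}, $\Psi(\lambda)\ll v\LL^{0.94}$. Let $Y_1,Y_2,\dots$ be independent with law $\lambda$, and put
$$
S_j=Y_1+\dots+Y_j,\qquad\kappa_j=H(S_j)-H(S_{j-1})=I(Y_1;S_j).
$$
The $\kappa_j$ are non-increasing by \eqref{eq:KV}, and $\kappa_v\le H(S_v)/v\ll\LL^{0.94}$. So there is a multiple $r$ of $v$, with $2v\le r\le\LL^3v$, such that
$$
\kappa_{r-v+1}-\kappa_r\ll\LL^{-2.06}.
$$

Put $W=S_r$, and let $\lambda_W$ be the law of $Y_1$ given $W$. The difference just bounded equals $I(Y_v;Y_1,\dots,Y_{v-1}|W)$. Furthermore,
\begin{gather*}
H(S_v|W)=H(S_v)+H(S_{r-v})-H(S_r)\le H(S_v)-v\kappa_r,\\
\E\,\KL(\lambda_W\|\mu)=\KL(\lambda\|\mu)+\kappa_r .
\end{gather*}
Minimality and Lemma \ref{lem:dec} now give
$$
\Psi(\lambda)\le\E\,\Psi(\lambda_W)\le\Psi(\lambda)-\tfrac12v\kappa_r+O\big(v\LL^{-0.03}\big).
$$
Therefore $\kappa_r=o(1)$. We also have
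$$
H(S_{r-1})\le\LL^3H(S_v)\ll v\LL^{3.94}=o(\ell).
$$

Lemma \ref{lem:inc}, applied to $S_{r-1}$ and $Y_r$, produces a subgroup $V$ of $G_1$ with $\log|V|=o(\ell)$ and a coset $\mathcal C$ of $V$ with $\lambda(\mathcal C)\ge\frac12$. Then
$$
\tfrac12\log\frac1{\mu(\mathcal C)}-\log2\le\KL(\lambda\|\mu)\ll\LL^{0.94},
$$
so $\mu(\mathcal C)\ge\exp(-\LL^{0.95})$. By \eqref{eq:G1}, the preimage of $V$ in $G$ has index at least $|G|^{\eta/8}$. \qed

\section{Proof of Theorem \ref{thm:primes}}

Let $Q=q^m$. For $\beta\in\F_Q^*$ put $A_\beta=\prod_{0\le i<m}(T-\beta^{q^i})$, so that
$$
\psi_m(\chi)=\sum_{\beta\in\F_Q^*}\chi(A_\beta).
$$
The units modulo $T^k$ form the group $\F_q^*\times\mathcal U$, where $\mathcal U$ consists of the classes with constant term $1$. The component of $A_\beta$ in $\mathcal U$ is $g_\beta=\prod_{i<m}(1-\beta^{-q^i}T)$.

For $g\in\mathcal U$ define $\pi_e(g)\in\F_q$, for $1\le e<k$, by $-Tg'/g\equiv\sum_e\pi_e(g)T^e$. The homomorphism $g\mapsto(\pi_e(g))_{p\nmid e}$ is surjective, as one sees from the elements $1-cT^e$. The subgroup $\mathcal U^p$ consists of the polynomials in $T^p$, so a comparison of orders shows that it is the kernel. Consequently the homomorphisms $\mathcal U\to\F_p$ correspond bijectively to the polynomials $f=\sum_{e<k,\,p\nmid e}c_ex^e\in\F_q[x]$, through $\phi_f=\Tr_{\F_q/\F_p}\sum_ec_e\pi_e$. We have
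\begin{equation}\label{eq:AS}
\phi_f(g_\beta)=\Tr_{\F_Q/\F_p}f(1/\beta).
\end{equation}

Put $\delta=\exp(-(\log k)^{1/3})$, assume that $\eps<1$, and fix $0<\eta<1$. For non-principal $\chi$ and $Q\ge k^3$, the bound $|\psi_m(\chi)|\le\delta Q$ follows from \eqref{eq:weil}. There remain $O(\log k)$ values of $m$ with $k^{1+\eps}\le Q\le k^3$. As $\eta$ is arbitrary, it suffices to show that, for each of them and for large $k$, fewer than $q^{3\eta k}$ characters have $|\psi_m(\chi)|>\delta Q$. Suppose otherwise.

Let $N\ge1/\eta$ be a fixed power of $p$, and let $G=\mathcal U/\mathcal U^N$. Since $|\mathcal U^N|\le q^{k/N}$, we have $\log|G|\gg k$, and $\widehat G$ has index at most $q^{1+\eta k}$ in $\X_k$. So some coset $\chi_1\widehat G$ contains at least $|G|^\eta$ of these characters. For $g\in G$ put
$$
\mu(g)=\frac1{Q-1}\sum_{g_\beta\mapsto g}1,\qquad a(g)=\frac1{Q-1}\sum_{g_\beta\mapsto g}\chi_1(A_\beta).
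$$
Theorem \ref{thm:inverse} applies with $n=Q$. Let $V$ be the subgroup generated by the coset it provides. Then $V$ has index at least $|G|^{\eta/8}/N$, and
\begin{equation}\label{eq:mass}
\mu(V)\ge\exp\big(-(\log Q)^{0.95}\big)=k^{-o(1)}.
\end{equation}

The group $G/V$ has exponent dividing $N$, so it has $\gg_\eta k$ cyclic factors. Hence the polynomials $f$ for which $\phi_f$ vanishes on $V$ form an $\F_p$-space of dimension $\gg_\eta k$. The set $E$ of degrees of its non-zero elements satisfies $|E|\gg_\eta k$.

Let $\kappa$ be the least integer with $p^\kappa\ge k$, and let $r=\lfloor\eps\kappa/6\rfloor$. Since $k^{1+\eps}\le Q\le k^3$, the hypotheses of Lemma \ref{lem:step} hold for large $k$. That lemma and \eqref{eq:AS} give
$$
\mu(V)\ll p^{-r}\ll k^{-\eps/6},
$$
which contradicts \eqref{eq:mass}. \qed

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor}}

For non-principal $\chi$ and $\operatorname{Re}s>\frac12$ we have
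\begin{equation}\label{eq:series}
\log L(s,\chi)=\sum_{m\ge1}\frac{\psi_m(\chi)}{mq^{ms}},\qquad-\frac{L'}{L}(s,\chi)=\log q\sum_{m\ge1}\frac{\psi_m(\chi)}{q^{ms}}.
\end{equation}

\subsection{Proof of the upper bounds}

Keep $\delta=\exp(-(\log k)^{1/3})$. Letting $\eps$ tend to $0$ slowly in Theorem \ref{thm:primes}, we obtain an integer $M\sim\log_qk$ and a set $\mathcal E_k$ of $q^{o(k)}$ characters, including the principal one, such that
$$
|\psi_m(\chi)|\le\min\big(\delta q^m,\;kq^{m/2}\big)\qquad\text{for }m>M\text{ and }\chi\notin\mathcal E_k .
$$
The two bounds cross at $q^m=(k/\delta)^2$. For $\frac12<\sigma<1$ it follows that
$$
\sum_{m\ge1}\frac{|\psi_m(\chi)|}{q^{m\sigma}}\ll_\sigma k^{1-\sigma+o(1)}+\delta\,(k/\delta)^{2-2\sigma},
$$
which proves \eqref{eq:strip}.

For $\sigma=1$, the terms of \eqref{eq:series} with $m>M$ contribute $O(\delta\log k)=o(1)$. For the others we use $|\psi_m(\chi)|\le q^m-1$. Since $M\log q\sim\log k$ and
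\begin{equation}\label{eq:mertens}
\sum_{m\le M}\frac{1-q^{-m}}m=\log M+\gamma+\log\big(1-\tfrac1q\big)+o(1),
\end{equation}
we obtain \eqref{eq:line}. \qed

\subsection{Proof of the lower bounds}

Let $\mathcal I$ be a coset disjoint from $\mathcal E_k$; all but $q^{o(k)}$ cosets have this property. We use the classical product of Fej\'er kernels. Let $M'$ be the largest integer with $q^{M'}\le k/(\log k)^6$, and let $R=\lfloor(\log k)^5\rfloor$. Put
$$
w(\chi)=\prod_P\frac1R\Big|\sum_{0\le j<R}\chi(P)^j\Big|^2,
$$
where $P$ runs over the monic primes $P\ne T$ of degree at most $M'$. We have
$$
R\sum_P\deg P\le2k/\log k<\lfloor\theta k\rfloor.
$$
By orthogonality, the means over $\mathcal I$ of $w$ and of $w|1-\chi(P)|^2$ are therefore $1$ and $2/R$. Hence the $w$-weighted mean of
$$
\sum_{m\le M'}q^{-m}\big|\psi_m(\chi)-(q^m-1)\big|
$$
is at most $M'^2\sqrt{2/R}=o(1)$.

Choose $\chi\in\mathcal I$ for which this sum is $o(1)$. Since $M'\sim M$, the terms of \eqref{eq:series} between $M'$ and $M$ contribute $o(1)$ to $\log L(1,\chi)$ and $o(\log k)$ to $\frac{L'}L(1,\chi)$. By \eqref{eq:mertens}, this $\chi$ attains both bounds in \eqref{eq:line} asymptotically. This proves Corollary \ref{cor}. \qed

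\subsection{An exceptional character}\label{sec:example}

The following example comes from a well-known family of supersingular curves (compare \cite{GV}). Let $j\ge1$ be maximal with $q^{j+1}+1<k$. Put $f=x^{q^{j+1}+1}-x^{q^j+1}$, and let $\chi$ be trivial on $\F_q^*$ and equal to $e^{2\pi i\phi_f/p}$ on $\mathcal U$. This character is non-principal.

For $m=2j+1$ the two monomials of $f$ take conjugate values on $\F_{q^m}$. Thus \eqref{eq:AS} gives $\psi_m(\chi)=q^m-1\asymp k^2$. By \eqref{eq:series}, the number $\psi_m(\chi)q^{-m\sigma}\log q$ is a Fourier coefficient of the periodic function $t\mapsto-\frac{L'}L(\sigma+it,\chi)$. Hence
$$
\max_t\Big|\frac{L'}{L}(\sigma+it,\chi)\Big|\gg k^{2-2\sigma}\qquad(\tfrac12<\sigma<1).
$$

\end{document}
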